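\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathbb R}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Up}{\Upsilon}
\newcommand{\bUp}{\overline\Upsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\arccot}{\operatorname{arccot}}

\begin{document}

\title{Coerciveness beyond strict proper position\\ and the supercritical LYZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

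\begin{abstract}
We find the exact condition on a pair of right-Noetherian polynomials under which solvability of the generalised Monge-Amp\`ere equation is equivalent to coerciveness. For polynomials with distinct real roots we prove the equivalence on non-convex spaces of potentials, in an optimal range. As an application, in the whole supercritical range and on any compact K\"ahler manifold carrying an almost calibrated potential, the LYZ equation is solvable if and only if its functional is coercive on the space of all almost calibrated potentials, and if and only if the Collins-Jacob-Yau inequalities hold.
\end{abstract}

\tableofcontents

\section{Introduction}

A guiding principle in K\"ahler geometry is that a variational equation is solvable exactly when its functional grows at infinity. For constant scalar curvature metrics this is a theorem of Berman-Darvas-Lu \cite{BDL} and Chen-Cheng \cite{ChenCheng}. For the J-equation it is due to Collins-Sz\'ekelyhidi \cite{CS}.

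For the equation of Leung-Yau-Zaslow \cite{LYZ}, the natural domain of the functional is the space of almost calibrated potentials of Collins-Yau \cite{CY}. Chu-Lee \cite{ChuLee} established the principle on this space in the hypercritical phase. In the rest of the supercritical range, the almost calibrated condition is not convex.

Chen-Ghosh-Wang \cite{CGW} reached the supercritical range by passing to a smaller, convex space. They work with two right-Noetherian polynomials, in the sense of Lin \cite{Lin1} and Fang-Ma \cite{FM1,FM2}. One defines the equation and the other defines the space. Their polynomials have degree $n$ and are in strongly strict and ideal proper position. The strongest result known to us is that of Chen-Liu-Nie \cite{CLN}. It allows any degree $2\le d\le n$, assumes only strict proper position, and adds a numerical criterion. Both papers obtain coerciveness from geodesics in the convex space \cite{CGN,GJWX}.

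In this paper we first determine the exact condition on the pair, and then dispense with convexity. Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge2$. Let $\chi$ be a smooth closed real $(1,1)$-form, and write $\chi_\varphi=\chi+\ddc\varphi$. Forms are identified with Hermitian matrices in unitary frames. For a real polynomial $p=\sum c_kx^k$ of degree at most $n$, put
\[
 g_p(A)=\sum_k c_k\binom nk^{-1}\sigma_k(A),\qquad
 G_p(\alpha)=\sum_k c_k\,\alpha^k\wedge\omega^{n-k}=g_p(\alpha)\,\omega^n .
\]
Let $G_p^{(j)}$ be the $j$-th formal derivative of $G_p$ in $\alpha$, and $V_p=\int_XG_p(\chi)$. Define $I_p$ and $J_p=-I_p$ on $C^\infty(X,\RR)$ by
\[
 I_p(0)=0,\qquad \frac{d}{dt}I_p(\varphi_t)=\int_X\dot\varphi_t\,G_p(\chi_{\varphi_t}).
\]

A polynomial $f$ of degree $d$ with positive leading coefficient is \emph{right-Noetherian} if the largest real roots of its derivatives exist and satisfy $r(f)\ge r(f')\ge\dots\ge r(f^{(d-1)})$. It is \emph{strictly} right-Noetherian if also $r(f)>r(f')$. Let $\Up_f$ be the component of $\{g_f>0\}$ that contains the large multiples of the identity, and let $\HH_f=\{\varphi:\chi_\varphi\in\Up_f\}$. A smooth $\varphi$ with $\chi_\varphi\in\partial\Up_f$ everywhere is called a \emph{principal solution} of $G_f(\chi_\varphi)=0$. The \emph{numerical condition} for $f$ is
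\begin{equation}\label{eq:N}
 \int_YG_f^{(k)}(\chi)>0\quad\text{for every irreducible $Y\subset X$ of codimension $1\le k\le d-1$.}
\end{equation}
For polynomials $f_i$ we write $G_i,V_i,I_i,J_i,\HH_i$. The distance $d_1$ is the path distance on $\HH_2$ for the norm $\int_X|\dot\varphi|\,G_2(\chi_\varphi)$.

\begin{thm}\label{thm:pair}
Let $f_1,f_2$ be monic right-Noetherian polynomials of degree $2\le d\le n$, with $f_1$ strictly right-Noetherian. Consider the condition
\begin{equation}\label{eq:W}
 f_1^{(k)}(x)\le0\quad\text{whenever }\ r(f_2^{(k)})\le x<r(f_1^{(k)}),\qquad 0\le k<d .
\end{equation}
\textup{(a)} Assume \eqref{eq:W}, $0\in\HH_2$ and $V_1=0$. Then every solution of $G_1(\chi_\varphi)=0$ in $\HH_2$ is principal, and the following are equivalent:
\begin{enumerate}
\item There is a principal solution.
\item There are $\delta,C>0$ with $J_1\ge\delta\,d_1(0,\cdot)-C$ on $\HH_2\cap\{I_2=0\}$.
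\item $J_1(\varphi)\to+\infty$ as $d_1(0,\varphi)\to\infty$ in $\HH_2\cap\{I_2=0\}$.
\item The numerical condition holds for $f_1$.
\end{enumerate}
\textup{(b)} If \eqref{eq:W} fails, there is a product of elliptic curves on which $G_1(\chi_\varphi)=0$ has a solution in $\HH_2$, while \textup{(2)} and \textup{(3)} are false.
\end{thm}

\emph{Proper position}, written $f_2\prec f_1$, means \eqref{eq:W} together with $r(f_2^{(k)})\le r(f_1^{(k)})$ for all $k$. It is \emph{strict} if $f_1/f_2\to-\infty$ as $x\downarrow r(f_2)$. Theorem \ref{thm:pair} needs neither the inequalities between the roots nor strictness. For example, it covers the J-equation $f_1=x^{n-1}(x-1)$ with $f_2=x^{n-1}(x+1)$. In the formulation of \cite{CGW} it gives the following.

\begin{cor}\label{cor:literal}
Let $f_1,f_2$ be monic right-Noetherian of degree $2\le d\le n$, with $r(f_2)<r(f_1)$ and $r(f_2^{(k)})\le r(f_1^{(k)})$ for all $k$. Solvability in $\HH_2$ is equivalent to \textup{(2)} for all $(X,\omega,\chi)$ with $0\in\HH_2$ and $V_1=0$ if and only if $f_2\prec f_1$.
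\end{cor}

Our second theorem uses no auxiliary polynomial. If $f$ is monic of degree $d$ with only real roots, then
\[
 g_f(A-tI)=\prod_{j=1}^d(\tau_j(A)-t),\qquad \tau_1(A)\le\dots\le\tau_d(A),
\]
and $\Up_f=\{\tau_1>0\}$. We work on the spaces
\[
 \HH^\eta=\{\varphi:\tau_2(\chi_\varphi)>\eta\}.
\]
The defining condition is not convex, and in general it gives no lower bound on $\Delta\varphi$. We measure the size of a potential by all of its translation invariant energies:
\[
 \NN(\varphi)=\max\{|I_p(\varphi)|:\ \deg p\le d,\ \|p\|\le1,\ V_p=0\},
\]
where $\|p\|$ is the largest absolute value of a coefficient. On the convex spaces $\HH_2\cap\{I_2=0\}$ one has $d_1(0,\cdot)\le C(\NN+1)$; see \eqref{eq:d1upper}.

\begin{thm}\label{thm:real}
Let $f$ be monic of degree $2\le d\le n$ with $d$ distinct real roots, and let $V_f=0$.

\noindent\textup{(a)} If $\eta>0$ and $0\in\HH^\eta$, then the following are equivalent:
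\begin{enumerate}
\item There is a principal solution.
\item There are $\delta,C>0$ with $J_f\ge\delta\NN-C$ on $\HH^\eta$.
\item The numerical condition holds for $f$.
\end{enumerate}
\textup{(b)} A principal solution minimises $J_f$ among all $\varphi$ with $\tau_2(\chi_\varphi)\ge0$.

\noindent\textup{(c)} Both ranges are optimal. On a flat product of elliptic curves with $\chi=r(f)\omega$, the inequality in \textup{(2)} fails on $\HH^0$, and $J_f$ is unbounded below on $\HH^\eta$ for every $\eta<0$.
\end{thm}

For the LYZ equation, let $\Theta(A)=\sum_j\arctan\lambda_j(A)$ and $\frac{n-2}2\pi<\hat\theta<\frac n2\pi$. Let $\mathcal J=J_p$ and $\mathcal C=I_q$, where $q+\ii p=e^{-\ii\hat\theta}(1+\ii x)^n$. The almost calibrated space is
\[
 \HH_{\rm ac}=\{\varphi:|\Theta(\chi_\varphi)-\hat\theta|<\pi/2\}.
\]

\begin{thm}\label{thm:lyz}
Assume $0\in\HH_{\rm ac}$ and $\operatorname{Im}\int_Xe^{-\ii\hat\theta}(\omega+\ii\chi)^n=0$. Then the following are equivalent:
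\begin{enumerate}
\item The equation $\Theta(\chi_\varphi)=\hat\theta$ has a smooth solution.
\item There are $\delta,C>0$ with $\mathcal J\ge\delta\NN-C$ on $\HH_{\rm ac}$.
\item There are $\delta,C>0$ with $\mathcal J(\varphi)\ge\delta\|\varphi\|_{L^1(\omega^n)}-C$ on $\HH_{\rm ac}\cap\{\mathcal C=0\}$.
\item $\operatorname{Im}\int_Ye^{-\ii(\hat\theta-k\pi/2)}(\omega+\ii\chi)^{n-k}>0$ for every irreducible $Y$ of codimension $1\le k<n$.
\end{enumerate}
A solution minimises $\mathcal J$ among all potentials with $\Theta\ge\hat\theta-\pi$.
\end{thm}

The equivalence of (1) and (4) was conjectured by Collins-Jacob-Yau \cite{CJY}. Building on Chen \cite{Chen}, Chu-Lee-Takahashi \cite{CLT} proved it for projective $X$. It follows from \cite{CLN} if some potential has $\Theta>\frac{n-2}2\pi$. Zhang \cite{Zhang} showed that on K\"ahler manifolds it is false without any such hypothesis.

Two questions are not settled here. Theorem \ref{thm:lyz} measures coerciveness by energies and by the $L^1$ norm, and says nothing about the path distance of $\HH_{\rm ac}$. The solutions in Theorem \ref{thm:pair}(b) are not principal, and we do not classify the pairs outside \eqref{eq:W} for which a principal solution forces coerciveness.

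The proofs use no geodesics in place of convexity. Given a potential $u$, we push it down by a flow that moves essentially only where $g_f\le0$, so that $J_f$ decreases. The flow is concave, and it keeps the form at each point $x$ close to the convex hull of $\Up_f$ and the single matrix $\chi_u(x)$. Thus the region in which we work only has to be star-shaped with respect to $\Up_f$. The flow ends near $\bUp_f$, where $J_f$ can be estimated directly. A second flow pushes potentials up. It yields the numerical criterion, and it makes the usual test potentials almost calibrated. The two flows are smooth substitutes for envelopes, in the spirit of Berman-Boucksom \cite{BB} and Berman \cite{Berman}.

Section 2 collects known results and facts about polynomials. Section 3 constructs the flows. Section 4 derives coerciveness from existence, Section 5 proves the numerical criteria, and Section 6 derives existence from coerciveness. Section 7 contains the examples that show optimality.

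\section{Preliminaries}

For matrices of size $m\ge\deg p$, we define $g_p$ and $\Up_p$ with $m$ in place of $n$. Write $p_t=p(\cdot+t)$, so that $g_{p_t}(A)=g_p(A+tI)$. On a subspace $W$ of codimension $j$, the form $G_p^{(j)}(\alpha)$ restricts to $g_{p^{(j)}}(\alpha|_W)\,\omega^{n-j}$. For a unit vector $\xi$,
\begin{equation}\label{eq:rankone}
 g_p(A+s\xi\xi^*)=g_p(A)+\tfrac sm\,g_{p'}(A|_{\xi^\perp}).
\end{equation}

The next statement combines \cite[Theorems 6.14, 6.15, 8.13, 10.10, 10.12]{FM1} and \cite[Theorem 8.2]{FM2}. See \cite[Section 2]{FLZZ} and \cite[Section 2]{CLN} for the form used here.

\begin{prop}[Lin, Fang-Ma]\label{prop:cones}
Let $p,q$ be right-Noetherian, with $\deg q\le\deg p=e\le m$.
\begin{enumerate}
\item $\Up_p$ is open, convex, unitarily invariant and stable under adding semipositive matrices. It is the set where $g_p$ and all its nonzero partial derivatives in the eigenvalues are positive. For $A\in\Up_p$ and $j\le e$ we have $g_{p^{(j)}}(A)>0$. Moreover, $A|_W\in\Up_{p^{(j)}}$ if $W$ has codimension $j<e$.
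\item If $r(q^{(k)})\le r(p^{(k)})$ for all $k<\deg q$, then $\Up_p\subset\Up_q$.
\item If $\deg q=e$ and $q\prec p$, then $\Up_p=\Up_q\cap\{g_p>0\}$. For $s\ge0$, the polynomial $p+sq$ is right-Noetherian, $q\prec p+sq$, and $\Up_p\subset\Up_{p+sq}$.
\end{enumerate}
\end{prop}

We note three consequences. First, for $e\ge2$, part (2) with $q=(x+C)^2$ gives
\begin{equation}\label{eq:trace}
 |A|\le\tr A+C\quad\text{on }\Up_p .
\end{equation}
Hence $\Delta\varphi\ge-C$ on $\HH_p$, and Green's formula gives
\begin{equation}\label{eq:green}
 \int_X(\sup\varphi-\varphi)\,\omega^n\le C\quad\text{on }\HH_p .
\end{equation}
Second, if $q\prec p$, then every zero of $g_p$ in $\Up_q$ lies in $\partial\Up_p$, because a nonconstant multi-affine polynomial has no local maximum. Third, if $p$ is strictly right-Noetherian, then $\bUp_p\subset\Up_{p+c}$ for small $c>0$. So the restrictions of a principal solution to hyperplanes form a compact subset of $\Up_{p'}$. In particular, a principal solution implies \eqref{eq:N}.

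\begin{lem}\label{lem:compare}
Let $p$ be right-Noetherian and $\eta>0$. Then $|g_q|\le C\|q\|\,g_p$ on $\bUp_p+\eta I$ whenever $\deg q\le\deg p$. Here $C$ depends only on $\eta$, $\deg p$, and upper bounds for $\|p\|$ and for the inverse of the leading coefficient of $p$.
\end{lem}
\begin{proof}
All terms of $g_p(A)=\sum_j\frac{\eta^j}{j!}g_{p^{(j)}}(A-\eta I)$ are nonnegative, and $q_\eta$ is a linear combination of the $p^{(j)}$.
\end{proof}

We use three recent theorems. The first two rest on \cite{CNX} and on the existence results of \cite{Lin2,FM3}.

\begin{thm}[{\cite[Theorem 1.1]{CLN}}]\label{thm:CLN}
Let $f_2\prec f_1$ strictly, both monic right-Noetherian of degree $2\le d\le n$. If $\HH_2\ne\emptyset$, $V_1=0$ and \eqref{eq:N} holds for $f_1$, then $G_1(\chi_\varphi)=0$ has a solution in $\HH_2$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{FLZZ}}]\label{thm:FLZZ}
Let $f$ be monic and strictly right-Noetherian of degree $2\le d\le n$, with $V_f=0$. Suppose that $\int_YG_f^{(j)}(\chi)\wedge\omega^{j-k}>0$ for every irreducible $Y$ of codimension $k\ge0$ and all $\max\{k,1\}\le j\le d$. Then $\HH_{f+c}\ne\emptyset$ for all small $c>0$.
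\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{GJWX}}]\label{thm:GJWX}
If $f_2$ is right-Noetherian and $0,\varphi\in\HH_2$, then $d_1(0,\varphi)\ge\int_X\max\{\varphi,0\}\,G_2(\chi_\varphi)$.
\end{thm}

\begin{cor}\label{cor:const}
If $p$ is monic right-Noetherian of degree $1\le e\le n$ and $\HH_p\neq\emptyset$, then $g_p(\chi_\psi)$ is constant for some $\psi\in\HH_p$. Under the hypotheses of Theorem \ref{thm:FLZZ}, there is a principal solution.
\end{cor}
\begin{proof}
For $e=1$ this is Poisson's equation. For $e\ge2$, apply Theorem \ref{thm:CLN} to $f_2=p$ and $f_1=p-V_p/\int_X\omega^n$. For the last assertion take $p=f+c$ and note that $f+c\prec f$.
\end{proof}

For a closed convex set $K$ and a matrix $B$, let $K_B$ be the closed convex hull of $K\cup\{B\}$.

\begin{lem}\label{lem:real}
Let $p$ be monic of degree $e\le m$ with only real roots. Then $t\mapsto g_p(A-tI)$ has real roots $\tau_1^p(A)\le\dots\le\tau_e^p(A)$, and:
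\begin{enumerate}
\item Each $\tau_j$ is nondecreasing in $A$, and $\tau_j((1-t)A+tB)\ge(1-t)\tau_j(A)+t\tau_1(B)$ for $0\le t\le1$.
\item $\tau_j^p(A)\le\tau_j^{p'}(A|_W)\le\tau_{j+1}^p(A)$ for every hyperplane $W$ and $j<e$.
\item Suppose the roots of $p$ are at least $\mu>0$ apart. Then $\tau_{j+1}-\tau_j\ge\mu$. If $\tilde p$ is real-rooted of degree $e$ and its roots are within $\gamma\le\mu/2$ of the corresponding roots of $p$, then $\tau_j^{\tilde p}\ge\tau_j^p-\gamma$.
\item Let $e\ge2$ and $K=\bUp_p$. If $\tau_2(B)\ge0$, then $\tau_2\ge0$ on $K_B$, and so $g_p\le0$ on $K_B\setminus K$. If $p$ is as in \textup{(3)}, $\tau_2(B)\ge\eta>0$ and $\tau_1(B)\ge-M$, then $\tau_2\ge c(\eta,M,\mu)>0$ on $K_B$.
\end{enumerate}
\end{lem}
\begin{proof}
We use two classical theorems from \cite{RS}. By the Grace-Walsh-Szeg\H{o} theorem, the polarization of $p$ does not vanish when all variables lie in the upper half-plane. So the roots $\tau_j$ are real. By Obreschkoff's theorem, two real polynomials interlace if and only if all their nonzero real linear combinations are real-rooted.

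(1) The polynomial $(A,z)\mapsto z^eg_p(A/z)$ is hyperbolic in the direction $(I,0)$. Its closed cone contains $(B-\tau_1(B)I,1)$ for every $B$, and $(B,0)$ for $B\ge0$. The roots are homogeneous, and by G\aa rding's theorem \cite{Garding,HL} they are nondecreasing in the directions of this cone.

(2) This follows from \eqref{eq:rankone} and Obreschkoff's theorem.

(3) Order the roots $r_j$ decreasingly, and suppose that $r_j(q)\ge r_j(p)\ge r_{j+1}(q)$ for all $j$. By linearity of $p\mapsto g_p$ and Obreschkoff's theorem, the $\tau_j^q(A)$ and the $\tau_j^p(A)$ interlace. Since $\sum_j\tau_j=\frac em\tr A-\sum_jr_j$, the order is $\tau_j^q\le\tau_j^p\le\tau_{j+1}^q$. Apply this to the pairs $(p_{-\mu},p)$ and $(p_{-\gamma},\tilde p)$.

(4) For $A\in K$, part (1) bounds $\tau_2((1-t)A+tB)$ below by $t\tau_2(B)$, and also by $(1-t)\tau_2(A)+t\tau_1(B)$. In the second case of the statement these bounds are at least $t\eta$ and $(1-t)\mu-tM$.
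\end{proof}

\section{Two flows}

In this section $K=\bUp_p$, where $p$ is right-Noetherian of degree at least two, and $\tau(A)=\max\{t:A-tI\in K\}$. A function of two matrices is called invariant if it is unchanged by simultaneous unitary conjugation.

\begin{lem}\label{lem:F}
Given $M\ge1$ and $0<\eta<1$, there is a smooth invariant function $F(A,B)$ such that:
\begin{enumerate}
\item $DF$ is bounded, $F_A$ is positive definite, and $F-C|B|^2$ is concave for some $C$;
\item $F(A,B)\le\tau(A)+3\eta$, and $F(A,B)\ge\eta$ if $A\in K$;
\item $F(B,B)\ge-M$ if $\tau(B)\ge-M$;
\item $F(A,B)\ge-M-2$ implies $A+2\eta I\in K_B$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\ell(a)=\inf_K\langle a,\cdot\rangle$, and let $a$ range over the matrices with $\tr a=1$ and $\ell(a)>-\infty$. These are semipositive, so $|a|\le1$. By separation, $\tau(A)=\inf_a(\langle a,A\rangle-\ell(a))$. The corresponding function $\tau_B$ of $K_B$ is given by the same formula with $\min\{\ell(a),\langle a,B\rangle\}$ in place of $\ell(a)$. Put
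\[
 R(A,B)=\inf_a\Big(\langle a,A\rangle+\eta\log\big(e^{-\ell(a)/\eta}+e^{-\langle a,B\rangle/\eta}\big)\Big).
\]
Then $\tau(A)\le R(A,B)\le\tau_B(A)+\eta$ and $R(B,B)\ge0$. Also $R$ is Lipschitz and nondecreasing in $A$, and $R-|B|^2/\eta$ is an infimum of concave functions.

Let $F_0=\min\{\tau(A),\frac{M+5}{\eta}R(A,B)\}$. Convolve $F_0$ in $(A,B)$ with a radial Gaussian so narrow that it changes by at most $\eta$, and add $2\eta$. The result $F$ satisfies $F_0+\eta\le F\le F_0+3\eta$, which gives (2)--(4). By \eqref{eq:trace}, $F_0(A-t\xi\xi^*,B)\to-\infty$ as $t\to\infty$ for $\xi\ne0$. Since the Gaussian is positive, $F_A>0$. The other parts of (1) are preserved by convolution.
\end{proof}

\begin{lem}\label{lem:long}
Let $H(A,B)$ be smooth and invariant with $H_A>0$. Suppose that $|DH|\le C_0$, $H\le\tau(A)+C_0$, and $H-C_0|B|^2$ is concave. Let $\beta$ be a smooth real $(1,1)$-form, $u$ a smooth function, and $\Psi:\RR\to\RR$ smooth and nondecreasing. Then
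\[
 \dot v=H(\chi_v,\beta)-\Psi(v-u),\qquad v(0)=u,
\]
has a smooth solution for all $t\ge0$. On $[0,T]$ we have $|\chi_v|\le C_T$, where $C_T$ depends on $H$ only through $C_0$ and $\sup|\dot v(0)|$.
\end{lem}
\begin{proof}
Short-time existence is standard. Let $\LL=\langle H_A,\ddc\,\cdot\,\rangle$. Then $(\partial_t-\LL+\Psi')\dot v=0$, so $\dot v$ and $v$ are bounded on $[0,T]$. Hence $\tau(\chi_v)\ge-C$, and \eqref{eq:trace} gives $|\chi_v|\le\tr\chi_v+C$.

Since $H$ is invariant, we may differentiate it in parallel unitary frames. The concavity assumption gives
\[
 \Delta\big(H(\chi_v,\beta)\big)\le\langle H_A,\Delta\chi_v\rangle+C .
\]
As $\chi_v$ is closed, $\Delta\chi_v=\ddc\tr\chi_v+\mathrm{Rm}*\chi_v$. Therefore
\[
 (\partial_t-\LL)\tr\chi_v\le C\big(1+|\chi_v|+|\nabla v|^2\big).
\]
By interpolation, $\sup|\nabla v|^2\le C\sup|v|\,(\sup|\Delta v|+\sup|v|)$. The maximum principle and Gronwall's inequality now bound $\tr\chi_v$. So $\chi_v$ stays in a compact set, on which the equation is concave and uniformly parabolic. The parabolic Evans-Krylov estimate in its complex form \cite{Chu} and the Schauder estimates give long-time existence.
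\end{proof}

\begin{prop}[Descent]\label{prop:descent}
Suppose that $\chi\in K$ everywhere. Let $u$ be smooth and $0<\eps<1$. There is a smooth path $v(t)$, $0\le t\le T$, with $v(0)=u$, such that:
\begin{enumerate}
\item $\dot v<0$ and $v\ge\min u-1$;
\item $\chi_v+\eps\omega\in K_{\chi_u}$ at every point and time, and $\chi_{v(T)}+\eps\omega\in K$;
\item $\int_0^T\int_{\{\chi_v\in K\}}|\dot v|\,(1+|\chi_v|)^n\,\omega^n\,dt\le\eps$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $M\ge1$ with $\tau(\chi_u)\ge-M$, put $\eta=\eps/5$, and take $F$ from Lemma \ref{lem:F}. For $\nu\ge1$ let
\[
 \Phi(r)=-\nu^{-1}\log(1+e^{-\nu r}).
\]
This function is concave, $0<\Phi'<1$, and $\Phi'\ge\frac12$ on $(-\infty,0]$. Moreover,
\[
 \min\{r,0\}-\nu^{-1}\le\Phi(r)<\min\{r,0\}.
\]
Solve $\dot v=\Phi(F(\chi_v,\chi_u))$ with $v(0)=u$. Lemma \ref{lem:long} applies with constants independent of $\nu$. By the maximum principle, $F\ge\dot v\ge-M-1$. This gives the first half of (2).

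We now use an estimate of Aronson-B\'enilan type \cite{AB}. Since $F$ is concave in $A$ and $F(\chi,\chi_u)\ge\eta$, we have $\LL v\le\Phi'(F)(F-\eta)$. Put $\theta=\eta/(2M+2)$ and $S=\theta t\dot v+v$. Then
\[
 (\partial_t-\LL)S\ge\big(\Phi(F)-F\Phi'(F)\big)+\big(\theta\Phi(F)+\eta\Phi'(F)\big).
\]
The first bracket is at least $\Phi(0)\ge-1/\nu$. The second is nonnegative where $F\le0$, and is at least $-1/\nu$ elsewhere. Hence $S\ge\min u-2t/\nu$.

Fix $T=(\osc u+1)/(\theta\eta)$ and require $\nu\ge2T$. Then $v\ge S\ge\min u-1$, which is (1). Since $v\le\max u$, we also get $F\ge\dot v\ge-\eta$ at time $T$. Thus $\tau(\chi_{v(T)})\ge-4\eta$, and (2) follows.

Finally, where $\chi_v\in K$ we have $F>0$, and so $|\dot v|\le1/\nu$. Neither $T$ nor the bound for $|\chi_v|$ depends on $\nu$. So (3) holds for large $\nu$.
\end{proof}

\begin{prop}[Ascent]\label{prop:ascent}
Let $u,\psi$ be smooth functions and $\beta$ a smooth form, with $\chi_u\ge\beta$ and $\chi_\psi\notin K$ everywhere. For every $\eps>0$ there is a smooth $w$ such that:
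\begin{enumerate}
\item $u\le w\le\psi+\max(u-\psi)+1$;
\item $\chi_w\notin K$ and $\chi_w+\eps\omega\in K_\beta$ everywhere;
\item $\chi_w+\eps\omega\in K$ on $\{w\ge u+1\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $M\ge1$ with $\tau(\beta)\ge-M$, and $0<\eta<\min\{1,\eps/5\}$ with $\tau(\chi_\psi)\le-6\eta$. Take $F$ from Lemma \ref{lem:F}. Let $\Psi$ be smooth, with $\Psi'\ge c$ for some $c>0$, and
\[
 \Psi(0)=-M-1,\qquad\Psi(1)=-\eta,\qquad\Psi\big(\osc(u-\psi)+1\big)\le0 .
\]
The solution of $\dot v=F(\chi_v,\beta)-\Psi(v-u)$ satisfies $|\dot v|\le Ce^{-ct}$ by the maximum principle. At a large time it gives a smooth $w$ with
\[
 |F(\chi_w,\beta)-\Psi(w-u)|<\eta .
\]

At a minimum of $w-u$ we have $\chi_w\ge\beta$, so $F\ge-M$ and $w>u$ there. Hence $w>u$ and $F>-M-2$ everywhere, and so $\chi_w+\eps\omega\in K_\beta$.

At a maximum of $w-\psi$ we have $F(\chi_w,\beta)\le F(\chi_\psi,\beta)\le-3\eta$, so $w<u+1$ there. This proves (1). It follows that $\Psi(w-u)\le0$ everywhere. Thus $F<\eta$ and $\chi_w\notin K$.

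Where $w\ge u+1$ we have $F>-2\eta$, and so $\tau(\chi_w)>-5\eta$.
\end{proof}

\section{Existence implies coerciveness}

In this section all polynomials have degree at most $d$. Put
\begin{equation}\label{eq:B}
 \BB_q(w)=\int_Xw\,G_q(\chi)-I_q(w)
 =\int_0^1(1-t)\int_X\ii\partial w\wedge\bar\partial w\wedge G_q'(\chi_{tw})\,dt .
\end{equation}
The second expression comes from the second variation of $I_q$. The same formula shows that, for right-Noetherian $q$, the functional $I_q$ is concave on $\{\varphi:\chi_\varphi\in\bUp_q\}$.

\begin{lem}\label{lem:local}
Let $p$ be right-Noetherian of degree $d$. Suppose that all restrictions of $\chi$ to hyperplanes lie in $\bUp_{p'}+2\eta I$, where $\eta>0$. If $\chi_w\in\bUp_p$, then $\BB_p(w)\ge0$ and $|\BB_q(w)|\le C\|q\|\BB_p(w)$, with $C$ as in Lemma \ref{lem:compare}.
\end{lem}
\begin{proof}
Fix a point where $\partial w\ne0$, and let $A_t$ be the restriction of $\chi_{tw}$ to $\ker\partial w$. The inner integrand in \eqref{eq:B} is $g_{q'}(A_t)$ times a positive factor independent of $t$ and $q$. By convexity, $A_t\in\bUp_{p'}$ for all $t$, and $A_t\in\bUp_{p'}+\eta I$ for $t\le\frac12$. Since $g_{q'}(A_t)$ is a polynomial in $t$ of degree less than $d$, Lemma \ref{lem:compare} gives
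\[
 \sup_{[0,1]}|g_{q'}(A_t)|\le C\int_0^{1/2}|g_{q'}(A_t)|\,dt\le C\|q\|\int_0^1(1-t)\,g_{p'}(A_t)\,dt.\qedhere
\]
\end{proof}

The next lemma is a version of the quasi-triangle inequality of \cite{BBEGZ}.

\begin{lem}\label{lem:triangle}
Let $q$ be right-Noetherian, $\chi,\chi_w,\chi_u\in\bUp_q$ and $w\le u$. Then $I_q(u)\ge I_q(w)$ and
\[
 \BB_q(u)\le C_d\big(\BB_q(w)+I_q(u)-I_q(w)\big).
\]
\end{lem}
\begin{proof}
On the triangle with vertices $0,w,u$, the function $P=-I_q$ is a convex polynomial of degree at most $d+1$ in barycentric coordinates. Let
\[
 D(x,y)=P(x)-P(y)-dP(y)(x-y)\ge0 .
\]
Then $D(u,0)=\BB_q(u)$, $D(w,0)=\BB_q(w)$ and $D(w,u)\le I_q(u)-I_q(w)$.

Suppose a convex polynomial on the triangle has $D(w,0)=D(w,u)=0$. Then it is affine on both edges through $w$. After subtracting its tangent plane at $w$, it is nonnegative and vanishes at the three vertices, so it is zero. Convex polynomials of degree at most $d+1$, taken modulo affine functions, form a closed cone in a finite-dimensional space. By compactness, $D(u,0)\le C_d(D(w,0)+D(w,u))$ on this cone.
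\end{proof}

\begin{lem}\label{lem:energy}
Let $h$ be right-Noetherian of degree $d$, $K=\bUp_h$, and $\chi\in K$. Let $u$ be smooth, and assume that
\begin{equation}\label{eq:visible}
 g_h\le0\quad\text{on }K_{\chi_u(x)}\setminus K\quad\text{for every }x\in X .
\end{equation}
Then for each $0<\eps<1$ there is a smooth $w\le u$ with
\[
 \chi_w\in\bUp_{h_\eps},\qquad I_h(w)\ge I_h(u)-C\eps,\qquad |I_q(w)|\le C\|q\|\ \text{ for all }q .
\]
The constant $C$ may depend on $u$, but not on $\eps$.
\end{lem}
\begin{proof}
Take the path $v$ of Proposition \ref{prop:descent} and put $w=v(T)$. Choose $M\ge1$ with $\chi_u\in K-MI$, and let $Q=h_{M+2}$. Then $\chi$ and all the $\chi_v$ lie in $\bUp_Q+I$. Since $w$ is bounded independently of $\eps$, Lemma \ref{lem:compare} gives
\[
 |I_q(w)|\le\sup|w|\int_0^1\!\!\int_X|G_q(\chi_{tw})|\,dt\le C\|q\|V_Q .
\]

Suppose that $A=\chi_v\notin K$ at some point. Then $g_h(A+sI)\le0$ for some $s\in[0,\eps]$. Indeed, either $A+sI\in\partial K$ for such an $s$, or \eqref{eq:visible} applies to $A+\eps I$. Since $\|h_s-h\|\le C\eps$, we get $g_h(A)\le C\eps\,g_Q(A)$. On the set $\{\chi_v\in K\}$ we use Proposition \ref{prop:descent}(3). As $\dot v<0$,
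\[
 I_h(w)-I_h(u)=\int_0^T\!\!\int_X\dot v\,G_h(\chi_v)\,dt\ge-C\eps\big(I_Q(u)-I_Q(w)\big)-C\eps\ge-C\eps.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:min}
Let $f$ be strictly right-Noetherian of degree $d$, and let $\varphi_*$ be a principal solution. Then $J_f(u)\ge J_f(\varphi_*)$ for every $u$ satisfying \eqref{eq:visible} with $h=f$.
\end{prop}
\begin{proof}
Replacing $\chi$ by $\chi_{\varphi_*}$, we may assume $\varphi_*=0$. Then $J_f=\BB_f$. Take $w$ from Lemma \ref{lem:energy}. Lemma \ref{lem:local} with $p=f_\eps$ gives $\BB_f(w)\ge(1-C\eps)\BB_{f_\eps}(w)\ge0$ for small $\eps$. Hence $J_f(u)\ge-C\eps$, and we let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}(b), and of $(1)\Rightarrow(2)$ in Theorem \ref{thm:real}(a)]
Part (b) follows from Proposition \ref{prop:min} and Lemma \ref{lem:real}(4).

For (2) we perturb the equation, as is done in \cite{CS,CLN}. Let $V_p=0$ and $\tilde f=f+\delta p$ with $\delta>0$ small. Then $\tilde f$ has distinct real roots close to those of $f$, and $V_{\tilde f}=0$. The linearisation of $G_f$ at $\varphi_*$ is elliptic and self-adjoint, and its kernel consists of the constants. The implicit function theorem gives a solution $\tilde\varphi$ of $G_{\tilde f}(\chi_{\tilde\varphi})=0$ near $\varphi_*$. By Lemma \ref{lem:real}(3), $\tau_2^{\tilde f}(\chi_{\tilde\varphi})>0$, so $\tilde\varphi$ is principal. The same lemma gives $\tau_2^{\tilde f}(\chi_u)\ge0$ for all $u\in\HH^\eta$. By (b),
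\[
 J_f(u)-\delta I_p(u)=J_{\tilde f}(u)\ge J_{\tilde f}(\tilde\varphi)\qquad(u\in\HH^\eta).
\]
Apply this to $\pm p$, with $p$ running through a basis of $\{V_p=0\}$.
\end{proof}

Now assume \eqref{eq:W}. The numbers $r_k=\min\{r(f_1^{(k)}),r(f_2^{(k)})\}$ are nonincreasing. Define $f_3$ by $f_3^{(d)}=d!$ and $f_3^{(k)}(x)=\int_{r_k}^xf_3^{(k+1)}$. It is monic and right-Noetherian, with $r(f_3^{(k)})=r_k$. Hence
\begin{equation}\label{eq:f3}
 f_3\prec f_1,\qquad\HH_2\subset\HH_3 .
\end{equation}
In particular, every solution in $\HH_2$ is principal.

Let $u\in\HH_2$ with $I_2(u)=0$. Then $\sup u\ge0$. Join $0$ to the constant $\sup u$, and this constant to $u$, by line segments. Each has length $V_2\sup u$, as in \cite{CGW}. With \eqref{eq:green} we obtain
\begin{equation}\label{eq:d1upper}
 d_1(0,u)\le2V_2\sup u\le2\BB_{f_2}(u)+C\le C(\NN(u)+1).
\end{equation}
The last inequality uses \eqref{eq:green} again, and the polynomial $f_2-V_2/\int_X\omega^n$.

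\begin{proof}[Proof of $(1)\Rightarrow(2)$ in Theorem \ref{thm:pair}]
First take the principal solution as the base point, so that $\chi\in\partial\Up_{f_1}$ and $J_1=\BB_{f_1}$. Let $h=f_1+sf_3$ with $0<s\le1$, and let $u\in\HH_3$. By Proposition \ref{prop:cones}(3), $\chi\in\bUp_h\subset\bUp_{f_3}$, and $g_h\le0$ on $\bUp_{f_3}\setminus\bUp_h$. Since $\bUp_{f_3}$ is convex, \eqref{eq:visible} holds. Take $w$ from Lemma \ref{lem:energy} and put $q=f_3(\cdot+\eps)$. Then
\begin{align*}
 J_1(u)&\ge J_1(w)+s\big(I_3(u)-I_3(w)\big)-C\eps\\
 &\ge J_1(w)+s\big(I_q(u)-I_q(w)\big)-C\eps,
\end{align*}
where $C$ may depend on $u$ and $s$.

We have $\Up_{f_1'}\subset\Up_{h'}\subset\Up_{h_\eps'}$. So Lemma \ref{lem:local} applies to $p=h_\eps$, with a constant $C_0\ge1$ independent of $s$, $\eps$ and $u$:
\[
 J_1(w)\ge\big(1-C_0(s+\eps)\big)\BB_{h_\eps}(w),\qquad 0\le\BB_q(w)\le C_0\BB_{h_\eps}(w).
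\]
Fix $s=1/(4C_0)$ and take $\eps\le s$. Then $J_1(w)\ge s\BB_q(w)$, and Lemma \ref{lem:triangle} gives $J_1(u)\ge sC_d^{-1}\BB_q(u)-C\eps$. Letting $\eps\to0$, we obtain
\[
 J_1\ge sC_d^{-1}\BB_{f_3}\quad\text{on }\HH_3 .
\]

Now return to the base point $0\in\HH_2$. This changes $J_1$ by a constant, and by \eqref{eq:green} it changes $\BB_{f_3}$ by a bounded amount. Lemma \ref{lem:local} with $p=f_3$ gives $\BB_{f_2}\le C\BB_{f_3}$ on $\HH_3$. We conclude by \eqref{eq:d1upper}.
\end{proof}

\section{The numerical criterion}\label{sec:num}

For pairs, the criterion reduces to the theorem of Chen-Liu-Nie.

\begin{proof}[Proof of $(4)\Rightarrow(1)$ in Theorem \ref{thm:pair}]
Let $f_3$ be as in \eqref{eq:f3}. Choose $x_0$ close to $r(f_3)$ with $f_1(x_0)<0$. We take $x_0>r(f_3)$ if $r(f_3)<r(f_1)$, and $r(f_1')<x_0<r(f_1)$ otherwise. Then $f_4=f_3-f_3(x_0)$ is right-Noetherian with $r(f_4)=x_0$, and $f_4\prec f_1$ strictly. Since $f_3(x_0)$ is small, $0\in\HH_4$. Theorem \ref{thm:CLN} gives a solution in $\HH_4$, and it is principal.
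\end{proof}

In the rest of this section, $f$ has $d$ distinct real roots, $V_f=0$ and $\tau_2(\chi)>0$. Let $\mu>0$ be a lower bound for the gaps between the roots of each $f^{(k)}$. For irreducible $Y$ of codimension $0\le k<d$, put
\[
 P_Y(t)=\int_YG_f^{(k)}(\chi+t\omega),\qquad t_0=\inf\{t:\HH_{f_t}\ne\emptyset\}.
\]
Then $P_Y(t_0)\ge0$ for all $Y$, and $t_0\ge0$ because $V_f=0$.

\begin{lem}\label{lem:null}
If there is no principal solution, then $P_Y(t_0)=0$ for some $Y$, and either $Y\ne X$ or $t_0>0$.
\end{lem}
\begin{proof}
Suppose that $P_Y(t_0)>0$ for all $Y\ne X$. Let $p$ be the monic multiple of $f^{(k)}$, of degree $e=d-k$. On $\Up_p$ we have $\tau_j^p\ge\mu$ for $j\ge2$. Hence
\[
 g_{p^{(i)}}=i!\,\sigma_{e-i}(\tau_1^p,\dots,\tau_e^p)\ge\mu^{e-i}\qquad(1\le i\le e).
\]
Integrate this over $Y$ for a potential in $\HH_{f_t}$, and let $t\downarrow t_0$. We get $\int_YG_f^{(k+i)}(\chi+t_0\omega)\wedge\omega^i>0$ for all $Y$, including $X$.

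So Corollary \ref{cor:const} gives a principal solution for $f_{t_0}-c$, where $c=P_X(t_0)/\int_X\omega^n\ge0$. If $c>0$, this solution lies in $\HH_{f_{t_0}}$, and by openness this contradicts the definition of $t_0$. Hence $P_X(t_0)=0$. Finally $t_0>0$, since $f$ has no principal solution.
\end{proof}

Fix such a $Y$, and put $m=n-k$. Let $p$ and $e$ be as in the proof above. Let $\pi_1:X_1\to X$ be an embedded resolution that is an isomorphism outside $Z=Y_{\rm sing}$. Let $Y_1$ be the smooth strict transform and $\kappa$ a K\"ahler form on $X_1$. As in \cite{DP}, we perturb the degenerate data:
\[
 \omega^b=\pi_1^*\omega+b\kappa,\qquad\chi^b=\pi_1^*\chi+Lb\kappa\qquad(b>0).
\]
Let $W\subset T_yX_1$ be an $m$-plane and $A$ a form at $\pi_1(y)$. Embed $W$ in $T_{\pi_1(y)}X\oplus W$ by $\xi\mapsto(d\pi_1\xi,\xi)$. With eigenvalues listed increasingly, the min-max principle gives
\begin{equation}\label{eq:minmax}
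 \lambda_j\big((\pi_1^*A+Lb\kappa)|_W\big)\ge\min\{\lambda_j(A),L\}\qquad(1\le j\le m),
\end{equation}
where the left side is taken relative to $\omega^b$. If $L\ge\lambda_n(A)$, then Lemma \ref{lem:real}(1) and (2) yield
\begin{equation}\label{eq:taulower}
 \tau_j^p\big((\pi_1^*A+Lb\kappa)|_W\big)\ge\tau_j^f(A)\qquad(1\le j\le e).
\end{equation}

\begin{lem}\label{lem:super}
Let $\gamma>0$. For every sufficiently large $L$, and every $b>0$ small enough depending on $L$, there is $\psi\in C^\infty(Y_1)$ with $\tau_1^p(\chi^b+\ddc\psi)\le-t_0+\gamma$ on $(Y_1,\omega^b)$.
\end{lem}
\begin{proof}
Take $t>t_0$ so close to $t_0$ that the average of $g_p((\chi+t\omega)|_Y)$ over $Y$ is less than $\gamma^e$. Take $\varphi\in\HH_{f_t}$ and $L\ge\max_X\lambda_n(\chi_\varphi)$. By \eqref{eq:taulower}, the class of $\chi^b+t\omega^b$ on $Y_1$ contains a form in $\Up_p$. By Corollary \ref{cor:const}, it contains one for which $g_p$ is constant. For small $b$ this constant is less than $\gamma^e$. Since $g_p\ge(\tau_1^p)^e$ on $\Up_p$, the lemma follows.
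\end{proof}

\begin{prop}\label{prop:destab}
If there is no principal solution, then the subvariety $Y$ of Lemma \ref{lem:null} is proper and $P_Y(0)\le0$. The inequality is strict if $t_0>0$.
\end{prop}
\begin{proof}
It suffices to show that $t_0>0$ implies $P_Y(0)<0$, since this also rules out $Y=X$. If $e=1$, then $P_Y$ is affine and increasing, and we are done.

Let $e\ge2$, $K=\bUp_p$ and $L\ge\max_X\lambda_n(\chi)$. By \eqref{eq:taulower} and Lemma \ref{lem:real}(4), $\tau_2^p\ge c$ on $K_{\chi^b}$ at every point of $Y_1$, with $c>0$ independent of $b$ and $L$. Put $s=\min\{c,t_0\}/3$, and take $\psi$ from Lemma \ref{lem:super} with $\gamma=s$. Then $\chi^b+\ddc\psi\notin K-sI$.

Apply Proposition \ref{prop:ascent} on $(Y_1,\omega^b)$ to the set $K-sI$, with $u=0$, $\beta=\chi^b$ and $\eps=s$. Note that $(K-sI)_\beta\subset K_\beta-sI$. We obtain a form cohomologous to $\chi^b$ with $\tau_1^p<-s$ and $\tau_2^p\ge c-2s\ge s$ everywhere. For this form $g_p\le-s^e$. Integrating over $Y_1$ and letting $b\to0$, we get $P_Y(0)<0$.
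\end{proof}

This proves $(3)\Rightarrow(1)$ in Theorem \ref{thm:real}(a).

\section{Coerciveness implies existence}

We use the test potentials of \cite{DP,LS,CY}. The leading term in Lemma \ref{lem:test}(1) is computed in \cite[Lemma 4.1]{CLN}. We include a proof because we also need the uniform error term and part (2).

Let $Y$ be irreducible of codimension $k\ge1$, and let $Z=Y_{\rm sing}$. Put $\varrho=\sum_\alpha\eta_\alpha^2\sum_j|f_{\alpha j}|^2$, where the $f_{\alpha j}$ are local generators of the ideal of $Y$ and the $\eta_\alpha^2$ form a partition of unity. Let
\[
 v_T=\log(\varrho+e^{-T}),\qquad T\ge0 .
\]
Then $-T\le v_T\le C$, and $v_T$ is bounded in $L^1$. By \cite[Lemma 2.1]{DP}, $\ddc v_T\ge-C_1\omega$ with $C_1$ independent of $T$.

\begin{lem}\label{lem:test}
Let $\deg p\le n$ and $0<a\le1$.
\begin{enumerate}
\item $I_p(av_T)=-\Sigma_p(a)T+O(1)$ uniformly in $a$ and $T$, where
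\[
 \Sigma_p(a)=\frac{(2\pi)^k}{(k+1)!}\,a^{k+1}\int_YG_p^{(k)}(\chi)+O(a^{k+2}).
\]
\item As $T\to\infty$, $G_p(\chi_{av_T})$ converges as a distribution to a measure whose mass on $Z$ is $O(a^{k+1})$.
\end{enumerate}
\end{lem}
\begin{proof}
Blow up the ideal of $Y$ and resolve the singularities, which lie over $Z$. On the resulting manifold, $\varrho$ is the squared norm of the canonical section of an effective divisor $E=E_0+E'$. Here $E_0$ is a $\mathbb P^{k-1}$-bundle over $Y\setminus Z$, and $E'$ maps into $Z$. We have $\ddc\log\varrho=2\pi[E]-\omega_E$ with $\omega_E$ smooth. We omit pull-backs from the notation.

Put $y=\varrho/(\varrho+e^{-T})$. Then $\partial_Tv_T=y-1$, and outside $E$
\[
 G_p(\chi_{av_T})=G_p(\chi-ay\omega_E)+a\ii\partial y\wedge\bar\partial\log\varrho\wedge G_p'(\chi-ay\omega_E).
\]
For a polynomial $\phi$, let $\Xi(y)=a\int_0^y\phi(s)G_p'(\chi-as\omega_E)\,ds$. The last term above, multiplied by $\phi(y)$, is $\ii\partial\,\Xi(y)\wedge\bar\partial\log\varrho$. The form $\Xi(y)\wedge\bar\partial\log\varrho$ is smooth, since $y\bar\partial\log\varrho=\bar\partial v_T$. For a smooth function $\zeta$, Stokes' theorem gives
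\begin{equation}\label{eq:stokes}
 \int\zeta\ii\partial\,\Xi(y)\wedge\bar\partial\log\varrho
 =\int\zeta\,\Xi(y)\wedge\omega_E-\int\ii\partial\zeta\wedge\Xi(y)\wedge\bar\partial\log\varrho .
\end{equation}
By dominated convergence, the right side tends to $2\pi\int_E\zeta\,\Xi(1)$ as $T\to\infty$.

With $\phi=1$, this shows that the limit in (2) is the sum of a smooth form and the measure $2\pi[E]\wedge\int_0^aG_p'(\chi-s\omega_E)\,ds$. The form $G_p^{(j)}(\chi)$ vanishes on $E'$ for $j\le k$, for dimension reasons. Taylor expansion in $s$ gives (2).

With $\phi(s)=1-s$ and $\zeta=1$, we get
\[
 -\frac{d}{dT}I_p(av_T)=2\pi\sum_{j\ge1}\frac{a^{j+1}}{(j+1)!}\int_E(-\omega_E)^{j-1}\wedge G_p^{(j)}(\chi)+O\big(\|1-y\|_{L^1}\big).
\]
The error is integrable in $T$, because $\int_0^\infty(1-y)\,dT=\log(1+1/\varrho)$ is in $L^1$. The terms with $j<k$ vanish. Integration along the fibres of $E_0$ gives the stated term for $j=k$.
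\end{proof}

\begin{proof}[End of the proofs of Theorem \ref{thm:pair}(a) and Theorem \ref{thm:real}(a)]
In Theorem \ref{thm:pair} it remains to prove $(3)\Rightarrow(4)$. Suppose that $\int_YG_1^{(k)}(\chi)\le0$ with $1\le k<d$. Let $u=av_T$ with $T=a^{-k-2}$, and let $a\to0$. Since $\chi_u\ge\chi-aC_1\omega$, we have $u\in\HH_2$ and $G_2(\chi_u)\ge c\,\omega^n$. By Lemma \ref{lem:test}, $J_1(u)\le C$. Since $\int_YG_2^{(k)}(\chi)>0$, we also have $I_2(u)\to-\infty$. For $\varphi=u-I_2(u)/V_2$, Theorem \ref{thm:GJWX} gives
\[
 d_1(0,\varphi)\ge c\int_X\varphi\,\omega^n\to\infty ,
\]
while $J_1(\varphi)=J_1(u)\le C$. So (3) fails. This argument uses neither \eqref{eq:W} nor the strictness of $f_1$.

In Theorem \ref{thm:real} it remains to prove $(2)\Rightarrow(3)$. If (3) fails, the same potentials $u$ lie in $\HH^\eta$ and satisfy $J_f(u)\le C$. Lemma \ref{lem:test} with $p=x^k-V_{x^k}/\int_X\omega^n$ shows that $\NN(u)\to\infty$.
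\end{proof}

We turn to the LYZ equation. For $\frac{n-2}2\pi<\theta<\frac n2\pi$, let $f^\theta$ be the monic multiple of $\operatorname{Im}(e^{-\ii\theta}(1+\ii x)^n)$. Then $g_{f^\theta}(A)$ is a positive multiple of $\sin(\Theta(A)-\theta)$. The function $t\mapsto\Theta(A-tI)$ decreases from $\frac n2\pi$ to $-\frac n2\pi$ and is $n$-Lipschitz. So $f^\theta$ has $n$ distinct real roots, and
\begin{equation}\label{eq:phase}
 \Theta\big(A-\tau_j(A)I\big)=\theta-(j-1)\pi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lyz}]
Let $f=f^{\hat\theta}$. By \eqref{eq:phase}, $\HH_{\rm ac}\subset\HH^{\pi/(2n)}$, and $\{\tau_2\ge0\}=\{\Theta\ge\hat\theta-\pi\}$. So Theorem \ref{thm:real} gives $(1)\Leftrightarrow(4)$, $(1)\Rightarrow(2)$ and the last assertion.

For $(2)\Rightarrow(3)$, let $q=\operatorname{Re}(e^{-\ii\hat\theta}(1+\ii x)^n)$, so that $\mathcal C=I_q$ and $V_q>0$. The polynomial $q-V_q/\int_X\omega^n$ shows that $|\int_X\varphi\,\omega^n|\le C\NN(\varphi)$ when $\mathcal C(\varphi)=0$. For $p=x-V_x/\int_X\omega^n$,
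\begin{equation}\label{eq:dirichlet}
 I_p(\varphi)=\int_X\varphi\,G_p(\chi)-\frac12\int_X\ii\partial\varphi\wedge\bar\partial\varphi\wedge\omega^{n-1}.
\end{equation}
By Poincar\'e's inequality, $\|\nabla\varphi\|_{L^2}^2\le C(\NN(\varphi)+1)$. Together these bounds give (3).

It remains to prove $(3)\Rightarrow(1)$. Suppose there is no solution, and let $Y$ be the proper subvariety of Proposition \ref{prop:destab}. Put $u_T=av_T$. The difficulty is that $\Theta(\chi_{u_T})$ may exceed $\hat\theta+\frac\pi2$ near $Y$. We claim that for small $a$ there are $w_T\in\HH_{\rm ac}$ with $u_T\le w_T\le C$ and
\begin{equation}\label{eq:claim}
 \limsup_{T\to\infty}\frac{|I_p(w_T)-I_p(u_T)|}{T}\le C\|p\|a^{k+2}\qquad(\deg p\le n),
\end{equation}
where $C$ is independent of $a$. If $\hat\theta\ge\frac{n-1}2\pi$ we take $w_T=u_T$. So assume that $\theta'=\hat\theta+\frac\pi2<\frac n2\pi$.

\emph{Step 1: construction.} Fix $a_0>0$ such that $\beta=\chi-a_0C_1\omega$ has $\Theta(\beta)>\theta'-\pi$, and let $a\le a_0$. Let $K=\bUp_{f^{\theta'}}=\{\Theta\ge\theta'\}$. By Lemma \ref{lem:real}(4), the function $\tau_2$ of $f^{\theta'}$ is at least some $c>0$ on $K_\beta$. Apply Proposition \ref{prop:ascent} to $u_T$, with $\psi=0$ and $\eps<\min\{c,\frac{\pi}{8n}\}$. The resulting $w_T$ lies in $\HH_{\rm ac}$ and satisfies $u_T\le w_T\le C$. Since $K$ and $\beta$ are bounded below, $\chi_{w_T}\ge-C\omega$.

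For a matrix of any size write $\vartheta(A)=\sum_j\arccot\lambda_j(A)$, and let $\hat\vartheta=\frac n2\pi-\hat\theta$. By Proposition \ref{prop:ascent}(3),
\begin{equation}\label{eq:noncontact}
 \vartheta(\chi_{w_T})<\hat\vartheta-\tfrac{3\pi}8\quad\text{on }\{w_T\ge u_T+1\}.
\end{equation}

\emph{Step 2: a barrier.} We use the notation of Section \ref{sec:num}. For matrices of size $m$ we have $\Up_{f^{(k)}}=\{\vartheta<\hat\vartheta\}$. By Lemma \ref{lem:super} we can fix $L$ with $m\arccot(L-1)<\frac\pi8$, a number $b>0$, and $\psi\in C^\infty(Y_1)$ such that
\[
 \vartheta(\chi^b+\ddc\psi)>\hat\vartheta-\tfrac\pi8\quad\text{on }(Y_1,\omega^b).
\]
Extend $\psi$ smoothly to $X_1$. Cover $Y_1$ by finitely many relatively compact charts in which $Y_1=\{z=0\}$, $z\in\mathbb C^k$. In a small neighbourhood $\Omega$ of $Y_1$, the same inequality holds on the tangent planes $W$ to the slices $\{z=\mathrm{const}\}$.

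Let $\varrho_1$ be the analogue of $\varrho$ for $Y_1\subset X_1$, and put
\[
 \bar w_T=\psi+a\log(\varrho_1+e^{-T}).
\]
The derivatives of $\varrho_1$ along the slices are $O(|z|^2)=O(\varrho_1)$. So $\ddc\log(\varrho_1+e^{-T})\le C_2\kappa$ on each such $W$. From now on let $aC_2\le b$.

We show that $w_T\circ\pi_1-\bar w_T$ is bounded above independently of $T$. Consider a point where it attains its maximum. If the point is outside $\Omega$, the bound is clear. If $w_T<u_T+1$ there, the bound follows from $\varrho\circ\pi_1\le C\varrho_1$. Otherwise, on $W$ we have
\[
 \pi_1^*\chi_{w_T}+(L-1)b\kappa\le\chi^b+\ddc\psi .
\]
By \eqref{eq:minmax} and \eqref{eq:noncontact}, the left side has $\vartheta<\hat\vartheta-\frac\pi4$. The right side has $\vartheta>\hat\vartheta-\frac\pi8$. This is impossible, since $\vartheta$ is decreasing.

Away from $Z$, the functions $\varrho_1$ and $\varrho\circ\pi_1$ are comparable. So for every neighbourhood $U$ of $Z$, we have $w_T-u_T\le C_U$ outside $U$. Everywhere, $0\le w_T-u_T\le aT+C$.

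\emph{Step 3: energies.} Choose $Q=(x+C)^n$, independent of $a$ and $T$, such that $\chi_{u_T}$ and $\chi_{w_T}$ lie in $\bUp_Q+I$. Lemma \ref{lem:compare} and the concavity of $I_Q$ give
\[
 |I_p(w_T)-I_p(u_T)|\le C\|p\|\big(I_Q(w_T)-I_Q(u_T)\big)\le C\|p\|\int_X(w_T-u_T)\,G_Q(\chi_{u_T}).
\]
The measures $G_Q(\chi_{u_T})$ are positive and have fixed mass. By Lemma \ref{lem:test}(2), we can choose $U$ with $\limsup_T\int_UG_Q(\chi_{u_T})\le Ca^{k+1}$. With Step 2, this proves \eqref{eq:claim}.

\emph{Conclusion.} Apply (3) to $w_T-\mathcal C(w_T)/V_q$, and note that $w_T$ is bounded in $L^1$. Divide by $a^{k+1}T$, and let $T\to\infty$ and then $a\to0$. Lemma \ref{lem:test} and \eqref{eq:claim} give, for some $\delta'>0$,
\[
 P_Y(0)\ge\delta'\Big|\int_YG_q^{(k)}(\chi)\Big| .
\]
By Proposition \ref{prop:destab}, both sides vanish and $t_0=0$. Take $\frac{n-2}2\pi<\theta<\hat\theta$. Since $t_0=0$, some potential has $\Theta>\theta$, and so $\int_YG_{f^\theta}^{(k)}(\chi)>0$. But $f^\theta$ is a linear combination of $f$ and $q$. This is a contradiction.
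\end{proof}

\section{Examples}

In this section $X=(\mathbb C/\mathbb Z[\ii])^n$ with the standard flat metric.

\begin{proof}[Proof of Theorem \ref{thm:pair}(b)]
If \eqref{eq:W} fails, there are $k$ and $x$ with $r(f_2^{(k)})<x<r(f_1^{(k)})$ and $f_1^{(k)}(x)>0$. Let $A$ be diagonal, with $n-k$ entries equal to $x$ and $k$ entries equal to a large number $L$. As a polynomial in $L$, each nonzero partial derivative of $g_{f_2}$ at $A$, including $g_{f_2}$ itself, has as leading coefficient a positive multiple of some $f_2^{(j)}(x)$ with $k\le j\le d$. So $A\in\Up_{f_2}$ for large $L$. In the same way, $g_{f_1}(A)>0$. But $A\notin\Up_{f_1}$, since $xI\notin\Up_{f_1^{(k)}}$.

Hence $t\mapsto g_{f_1}(A+tI)$ has a first positive zero, where its derivative is nonpositive. Let $\chi$ be the constant form given by this matrix $A+tI$. Then $0\in\HH_2$ and $G_1(\chi)=0$, and some partial derivative $\partial g_{f_1}/\partial\lambda_i$ is nonpositive at $\chi$. The divisor $\{z_i=0\}$ violates \eqref{eq:N}. By the proof of $(3)\Rightarrow(4)$, conditions (2) and (3) fail.
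\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:literal}]
The proof above does not use the strictness of $f_1$, so it shows that $f_2\prec f_1$ is necessary.

Conversely, let $f_2\prec f_1$. If $r(f_1')=r(f_1)$, then $f_1'\le0$ on $[r(f_2),r(f_1)]$. This forces $f_1(r(f_2))>0$, contradicting \eqref{eq:W}. So $f_1$ is strictly right-Noetherian. For small $c>0$ we have $\bUp_{f_1}\subset\Up_{f_1+c}\subset\Up_{f_2}$. Thus the principal solutions are exactly the solutions in $\HH_2$, and Theorem \ref{thm:pair}(a) applies.
\end{proof}

The strictness of $f_1$ cannot be dropped from Theorem \ref{thm:pair}. Take $f_1=x^n$, $f_2=x^{n-1}(x+1)$ and $\chi=\operatorname{diag}(0,1,\dots,1)$. Then $f_2\prec f_1$ and $\chi\in\Up_{f_2}\cap\partial\Up_{f_1}$, but $\{z_2=0\}$ violates \eqref{eq:N}.

\begin{proof}[Proof of Theorem \ref{thm:real}(c)]
Let $r=r(f)$ and $\chi=r\omega$, so that $0$ is a principal solution. Let $Y$ be the product of the last $n-1$ factors, and put $\psi_s=s\cos(2\pi\operatorname{Re}z_2)$. Then
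\[
 b_s:=g_{f'}(\chi_{\psi_s}|_Y)=f'(r)-cs\cos(2\pi\operatorname{Re}z_2),
\]
where $f'(r)>0$ and $c>0$. Let $s_*=f'(r)/c$. For $0\le s<s_*$, continuity in $s$ gives $\tau_1^{f'}(\chi_{\psi_s}|_Y)>0$. Given $\eta<0$, we have $\tau_1^{f'}(\chi_{\psi_s}|_Y)>\eta$ for $s$ slightly larger than $s_*$.

For $0\ne\zeta\in C^\infty(Y)$ and small $a>0$, put
\[
 u_N=\psi_s+a\zeta\cos(2\pi N\operatorname{Re}z_1),\qquad N=1,2,\dots
\]
By Lemma \ref{lem:real}(2), $\tau_2^f(\chi_{u_N})\ge\tau_1^{f'}(\chi_{u_N}|_Y)$. So for small $a$ and all $N$, we have $u_N\in\HH^0$ in the first case and $u_N\in\HH^\eta$ in the second.

Expand $J_f(u_N)$ by \eqref{eq:B} with base point $\psi_s$. Each factor $N$ is accompanied by $dz_1$ or $d\bar z_1$. Using also \eqref{eq:dirichlet}, we find constants $c_1,c_2>0$ independent of $s$ and $\zeta$ such that
\begin{align*}
 J_f(u_N)&=c_1a^2N^2\Big(\int_Y\zeta^2b_s\,\omega^{n-1}+O(a)\Big)+O(N),\\
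 \NN(u_N)&\ge c_2a^2N^2\int_Y\zeta^2\,\omega^{n-1}-O(1).
\end{align*}
For $s>s_*$, take $\zeta$ supported in $\{b_s<0\}$ and $a$ small. Then $J_f(u_N)\to-\infty$.

For $s<s_*$, take $\zeta$ supported in $\{b_s<2\min b_s\}$ and $a$ small. Then $\NN(u_N)\to\infty$ and
\[
 \limsup_{N\to\infty}\frac{J_f(u_N)}{\NN(u_N)}\le\frac{3c_1}{c_2}\min b_s .
\]
The right side tends to $0$ as $s\uparrow s_*$. So $J_f$ is not coercive on $\HH^0$.
\end{proof}

\end{document}
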